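\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\eps}{\varepsilon}
\newcommand{\lam}{\lambda}
\newcommand{\fp}{\mathfrak p}
\newcommand{\one}{\mathbf 1}
\newcommand{\Ent}{\operatorname{Ent}}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{question}{Question}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}

\begin{document}
\title[Phase transitions for finite-range pair potentials]{First-order phase transitions for point processes with finite-range pair potentials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that in every dimension $d\ge2$ there is a radial, finite-range, repulsive pair potential whose Gibbs point process on $\R^d$ has a first-order phase transition. The main tool is an upper bound on the surface pressure that holds for regions of every shape and requires no decay of correlations. From this bound we obtain:
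\begin{enumerate}
\item A criterion for a jump in the density that needs only rough free energy estimates on one length scale.
\item The transition for a repulsive potential.
\item A first-order transition for hard spheres with a square-well attraction of any large finite range, at all low temperatures.
\end{enumerate}
\end{abstract}
\maketitle

\section{Introduction}

A Gibbs point process describes identical particles in $\R^d$ that interact through a pair potential~\cite{Ruelle}. Real gases condense, and their density jumps when they do. It is a long-standing problem to prove that such a jump occurs for a pair potential of finite range; a form of this problem is on Simon's list~\cite{Simon}.

Transitions have been established in several related settings. Lebowitz and Penrose~\cite{LP} obtained one in the limit of infinite interaction range, and Johansson~\cite{Joh} for a slowly decaying potential on the line. Ruelle~\cite{RuelleWR} and Georgii and H\"aggstr\"om~\cite{GH} treated mixtures of several species. Lebowitz, Mazel, and Presutti~\cite{LMP} proved a liquid--vapor transition for one species at finite range, with the help of a four-body interaction. He, Jauslin, Lebowitz, and Peled~\cite{HJLP} use a pair interaction that is tied to a fixed partition of space into boxes, and so is not translation invariant. Bowen, Michelen, and Perkins~\cite{BMP} proved a transition for hard spheres in the hyperbolic plane.

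For repulsive potentials on $\R^d$, the known results point the other way. Michelen and Perkins~\cite{MP} proved strong spatial mixing in an explicit range of activities and derived identities for the pressure and surface pressure. G\"obel, Jenssen, Michelen, Pappik, Perkins, and Schiller~\cite{GJMPPS} ruled out transitions in a larger range, and found repulsive potentials with no transition at any activity.

We give a bound on the surface pressure, a quantity studied in~\cite{MP}, that works at phase coexistence, and use it to prove that transitions do occur. To our knowledge these are the first examples for one species in $\R^d$ with a translation-invariant pair potential of finite range.

We first fix notation. Let $\phi:\R^d\to(-\infty,\infty]$ be an even function. It is \emph{repulsive} if $\phi\ge0$, \emph{radial} if $\phi(v)$ depends only on $\|v\|$, and of \emph{finite range} if it has bounded support. The partition function of a bounded region $\Lambda$ at activity $\lam>0$ is
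\[
Z_\Lambda(\lam)=\sum_{k\ge0}\frac{\lam^k}{k!}\int_{\Lambda^k}e^{-\sum_{i<j}\phi(v_i-v_j)}\,dv_1\cdots dv_k\,.
\]
The \emph{pressure} $p(\lam)$ is the limit of $|\Lambda|^{-1}\log Z_\Lambda(\lam)$ along cubes. It is convex in $\log\lam$, and $\lam p'(\lam)$ is the density of particles. A \emph{first-order phase transition} is a point at which the density jumps.

A \emph{packing} is a set of points at mutual distance at least $1$. We write $\rho$ for the supremum of the densities of periodic packings in $\R^d$.

\subsection{Results for point processes}

\begin{theorem}\label{thmRep}
For every $d\ge2$ there are a radial, finite-range, repulsive potential $\phi$ on $\R^d$ and an activity $\lam_c\in(0,\infty)$ such that
\begin{equation}\label{eqJump}
\lam_c\,p'(\lam_c+)-\lam_c\,p'(\lam_c-)\ge\rho/2\,.
\end{equation}
\end{theorem}

The potential is given in~\eqref{eqPhi}. It takes four values, including $+\infty$, and it is not a monotone function of the distance. The same method applies to a textbook model with attraction.

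\begin{theorem}\label{thmWell}
For every $d\ge2$ there is a constant $r_0$ so that the following holds for all $r\ge r_0$ and $\beta\ge r_0r^{-d}$. Let $\phi(v)$ equal $+\infty$ for $\|v\|<1$, equal $-\beta$ for $1\le\|v\|\le r$, and vanish for $\|v\|>r$. Then~\eqref{eqJump} holds for some $\lam_c\in(0,\infty)$.
\end{theorem}

\subsection{A criterion for a jump}

Both theorems follow from a statement about lattice systems. We call the elements of $\Z^d$ \emph{cells} and write $x\sim y$ if $\|x-y\|_\infty=1$. Edges, neighbors, and connectivity refer to this graph. For finite $V\subset\Z^d$, let $\partial V$ be the set of cells of $V$ with a neighbor outside $V$. Let $Q_n=\{1,\dots,n\}^d$.

A \emph{cell system} consists of a finite measure space $(\Omega,d\omega)$ and a translation-invariant family of functions $\Phi_{xy}(\omega_x,\omega_y)\in(-\infty,\infty]$, one for each edge, which are bounded on the set where they are finite. Let $H_V$ be the sum of $\Phi_{xy}$ over the edges inside $V$, and set
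\[
\Xi(V)=\int e^{-H_V}\,d\omega_V\,.
\]
For disjoint $\Gamma,S$, let $H_{\Gamma|S}$ be the sum over the edges inside $\Gamma\cup S$ that meet $\Gamma$.

Each state also has a \emph{sign} $\sigma(\omega)\in\{+,-\}$ and two \emph{impurities} $m^+(\omega),m^-(\omega)\in[0,1]$, which measure its distance from the two phases. We abbreviate $\sigma_x=\sigma(\omega_x)$, $m^\pm_x=m^\pm(\omega_x)$, and $m_x=m_x^{\sigma_x}$. An edge \emph{disagrees} if its endpoints have different signs, and $I_\Gamma$ is the number of disagreeing edges inside $\Gamma$.

\begin{defn}\label{defTwo}
A cell system is \textbf{two-phase} with parameters $(A,U,\eps)$ if for all disjoint finite $\Gamma,S$, all $\omega_S$ with $H_S<\infty$, and both signs $\tau$,
\begin{align}
\int \exp\Big(-H_{\Gamma|S}+U\sum_{x\in\Gamma}m_x+UI_\Gamma\Big)\,d\omega_\Gamma&\le e^{\eps|\Gamma|}\,,\tag{C1}\label{C1}\\
\int \one\{\sigma\equiv\tau\text{ on }\Gamma\}\,e^{-H_{\Gamma|S}}\,d\omega_\Gamma&\ge\exp\Big(-\eps|\Gamma|-AU\sum_{y\in S,\ y\sim\Gamma}m_y^\tau\Big)\,.\tag{C2}\label{C2}
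\end{align}
\end{defn}

The error $\eps$ will be large, though small compared with $U$. Nothing is assumed about correlations within either phase.

\begin{theorem}\label{thmCrit}
For every $d\ge2$ and $A\ge1$ there is $\eta_0>0$ so that the following holds. Let $0<\eta\le\eta_0$ and $U\ge\eta^{-2}$, and consider a two-phase system with parameters $(A,U,A\eta^2U)$. Suppose $\nu:\Omega\to\R$ satisfies
\begin{equation}\label{eqNu}
|\nu-1|\le A(m^++\eta^2)\,,\qquad |\nu|\le A(m^-+\eta^2)\,.
\end{equation}
Let $f(t)=\lim_n n^{-d}\log\Xi(Q_n)$, computed with $e^{t\nu(\omega)}d\omega$ in place of $d\omega$. Then $f'(t_c+)-f'(t_c-)\ge1/2$ for some $|t_c|<\eta U$.
\end{theorem}

\subsection{Methods}

Our surface pressure argument resembles the sequential cavity method of Gamarnik and Katz~\cite{GK}, as developed for point processes in~\cite{MP}. One visits a region in order and writes $\log Z$ as a sum of local terms, each seen from the edge of a half-space. Under strong spatial mixing the terms in the bulk are close to the pressure, so $\log Z_\Lambda-|\Lambda|p$ is a surface term.

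At coexistence, spatial mixing fails. We therefore take the local terms to be conditional free energies, and let the monotonicity of conditional entropy replace mixing, as in the proof of Shearer's inequality. Combined with a random partition of space of the kind used by Kleinberg and Tardos~\cite{KT}, this bounds the surface pressure of any region that is filled by one phase. A Peierls argument shows that a smallest counterexample to the bound would be such a region.

This step takes the place of the cluster expansions in Pirogov--Sinai theory~\cite{PS,Zah}, from which the induction on volume comes. The final step is a forbidden gap argument in the spirit of Biskup and Koteck\'y~\cite{BK}.

In Theorem~\ref{thmRep}, a narrow window in the hard core lets several particles share one position, as in the cluster crystals of Likos, Lang, Watzlawek, and L\"owen~\cite{Likos}. At high activity we get a dense packing of single particles and tight pairs. The tail of $\phi$ consists of many thin random shells. As in~\cite{MP}, we regard fixed particles as an activity function felt by the next particle, and we average this function over a small cube. The averaged interaction favors like neighbors, so singles and pairs separate.

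\subsection{Open questions}

Our proofs say nothing about the positional order of the dense phases, and they do not treat hard spheres without a tail.

\begin{question}
Does Theorem~\ref{thmRep} hold for a potential that is nonincreasing in $\|v\|$?
\end{question}

\begin{question}
For large $r$, does the transition of Theorem~\ref{thmWell} persist up to the critical temperature of the Lebowitz--Penrose limit?
\end{question}

\subsection{Outline}

Section~\ref{secPrelim} collects two basic facts. Section~\ref{secSurf} bounds the surface pressure, and Section~\ref{secGap} deduces Theorem~\ref{thmCrit}. We prove Theorem~\ref{thmWell} in Section~\ref{secWell} and Theorem~\ref{thmRep} in Section~\ref{secRep}.

\section{Preliminaries}\label{secPrelim}

In Sections~\ref{secPrelim}--\ref{secGap} we consider a two-phase system with parameters $(A,U,\eps)$. The positive constants $C,c$ depend only on $d$ and $A$.

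\begin{lemma}\label{lemP}
The limit $\fp=\lim_n n^{-d}\log\Xi(Q_n)$ exists, $|\fp|\le\eps$, and $\log\Xi(Q_n)\ge\fp n^d-C\eps n^{d-1}$.
\end{lemma}
\begin{proof}
Taking $S=\emptyset$ in Definition~\ref{defTwo} gives $|\log\Xi(V)|\le\eps|V|$. By~\eqref{C1} we have $\Xi(V)\le e^{\eps|\Gamma|}\Xi(V\setminus\Gamma)$ for $\Gamma\subset V$. Fill a large cube with copies of $Q_n$ separated by corridors of width one, and let $\Gamma$ be the leftover cells. This gives
\[
\limsup_k k^{-d}\log\Xi(Q_k)\le(n+1)^{-d}\big(\log\Xi(Q_n)+C\eps n^{d-1}\big)\,,
\]
and the claims follow.
\end{proof}

A \emph{cut} in $\Z^d$ or in $Q_n$ is the set $\nabla W$ of edges leaving a set $W$ of cells. A set of edges is \emph{connected} if the graph it forms is connected. A \emph{solid} is a finite connected subset of $\Z^d$ with connected complement. The next lemma is standard; see~\cite{Timar}.

\begin{lemma}\label{lemCut}
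Every connected component of a cut is a cut. At most $C^k$ solids $W$ with $|\nabla W|=k$ contain a given cell.
\end{lemma}
\begin{proof}
Triangles generate the cycle space of our graph. A triangle contains zero or two edges of a cut, and in the second case these lie in the same component. So each component meets every cycle in an even number of edges, which makes it a cut.

If $W$ is a solid, no nonempty proper subset of $\nabla W$ is a cut, so $\nabla W$ is connected. It meets both horizontal rays from any cell of $W$, and hence has an edge within distance $k$ of that cell. There are at most $C^k$ such connected edge sets.
\end{proof}

\section{The surface pressure}\label{secSurf}

\begin{prop}\label{propSurf}
There is $c_0=c_0(d,A)>0$ so that if
\begin{equation}\label{eqRange}
\max\{1,\log U\}\le\eps\le c_0U\,,
\end{equation}
then $\log\Xi(V)\le\fp|V|+C\eps|\partial V|$ for every finite $V\subset\Z^d$.
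\end{prop}

Set $T=C_1\eps$ and $K=C_2\eps$. We choose $C_1$ large, then $C_2$ large, and then $c_0$ small. In the next three subsections the constants $C,c$ do not depend on these choices. We select a phase by a weak boundary field:
\[
\Xi^\tau(V)=\int\exp\big(-H_V-T\,\#\{y\in\partial V:\sigma_y\ne\tau\}\big)\,d\omega_V\,.
\]
Since $\Xi(V)\le e^{T|\partial V|}\Xi^+(V)$, it suffices to prove that
\begin{equation}\label{eqU}
\log\Xi^\tau(V)\le\fp|V|+K|\partial V|\qquad\text{for all $V$ and $\tau$.}
\end{equation}

Suppose not, and take a counterexample $V$ with the fewest cells. The two signs play the same role, so we may assume $\Xi^+(V)\ge\Xi^-(V)$. Then~\eqref{eqU} fails for $\Xi^+(V)$. Let $\mu$ be the probability measure with partition function $\Xi^+(V)$.

\subsection{A smallest counterexample is pure}

\begin{lemma}\label{lemSign}
For every $x\in V$ we have $\mu(\sigma_x=-)\le1/U$.
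\end{lemma}
\begin{proof}
Call the cells of $\partial V\cup V^c$ \emph{marked}. If $\sigma_x=-$, let $D_0$ be the component of $x$ in $\{y\in V:\sigma_y=-\}$. Let $D$ be the union of $D_0$ and the components of $\Z^d\setminus D_0$ that contain no marked cell. Then $D\subset V$ is connected, and every cell of $D\cap\partial V$ has sign $-$. Moreover every edge in the set $F$ of edges from $D$ to $V\setminus D$ disagrees.

We bound the probability $\mu(D)$ of a given value of $D$. Let $\Gamma$ be the set of endpoints of $F$, and set $V_-=D\setminus\Gamma$ and $V_+=V\setminus(D\cup\Gamma)$. No edge joins $V_-$ to $V_+$. Each cell of $\partial V_\pm$ lies in $\partial V$ or is adjacent to $\Gamma$, so
\[
|\partial V_+|+|\partial V_-|\le|\partial V|+C|F|\,.
\]
For the same reason, on our event the boundary penalty in $\Xi^+(V)$ exceeds the sum of the penalties in $\Xi^+(V_+)$ and $\Xi^-(V_-)$ by at least $T|D\cap\partial V|-CT|F|$. We also have $I_\Gamma\ge|F|$. Integrating over $\omega_\Gamma$ with~\eqref{C1} gives
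\[
\Xi^+(V)\,\mu(D)\le e^{-T|D\cap\partial V|-(U-CT)|F|}\;\Xi^+(V_+)\,\Xi^-(V_-)\,.
\]
If $D\ne V$, then~\eqref{eqU} holds for $V_+$ and $V_-$ by minimality, while it fails for $V$. If $D=V$, we use $\Xi^-(V)\le\Xi^+(V)$ instead. In both cases, as $|\fp|\le\eps$ and $c_0$ is small,
\[
\mu(D)\le e^{-T|D\cap\partial V|-(U-CT-CK)|F|}\le e^{-\frac T2|D\cap\partial V|-cT|\nabla D|}\,.
\]
Here $\nabla D$ is the cut in $\Z^d$, and we used $|\nabla D|\le|F|+3^d|D\cap\partial V|$.

It remains to sum over $D$. Let $R_1,\dots,R_k$ be the finite components of $\Z^d\setminus D$, and let $\bar D=D\cup\bigcup_iR_i$. Since $d\ge2$, the sets $\bar D$ and $R_i$ are solids, and their cuts partition $\nabla D$. Each $R_i$ contains a marked cell. By Lemma~\ref{lemCut}, the sum of $e^{-cT|\nabla W|}$ over solids $W$ containing a given cell is at most $\theta:=Ce^{-cT}$.

Given $\bar D$, go through its marked cells in a fixed order, skipping those in sets $R_i$ already chosen. The current cell either lies in $D\cap\partial V$, which contributes the factor $e^{-T/2}$, or lies in a new $R_i$, whose choices have total weight at most $\theta$. These decisions determine $D$, and $e^{-T/2}+\theta\le1$. So the sum over all $D$ with a given $\bar D$ is at most $e^{-cT|\nabla\bar D|}$, and $\mu(\sigma_x=-)\le\theta$. By~\eqref{eqRange}, $\theta\le1/U$ when $C_1$ is large.
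\end{proof}

\begin{lemma}\label{lemPure}
For every $x\in V$ we have $\E_\mu m_x^+\le C\eps/U$.
\end{lemma}
\begin{proof}
Let $\Gamma_k=\{y\in V:\|y-x\|_\infty\le k\}$ and $b_k=\sum_{y\in\Gamma_k}\E_\mu m^+_y$. The boundary penalty is nonnegative, and it vanishes on cells of sign $+$. So~\eqref{C1} and~\eqref{C2} give
\[
\E_\mu\Big[e^{U\sum_{y\in\Gamma_k}m_y}\,\Big|\,\omega_{V\setminus\Gamma_k}\Big]\le\exp\Big(2\eps|\Gamma_k|+AU\sum_{y\in\Gamma_{k+1}\setminus\Gamma_k}m^+_y\Big)\,.
\]
Apply Jensen's inequality, the bound $m_y^+\le m_y+\one\{\sigma_y=-\}$, and Lemma~\ref{lemSign}. We obtain $b_k\le3(\eps/U)(2k+1)^d+A(b_{k+1}-b_k)$, and so
\[
b_k\le\frac{A}{A+1}\,b_{k+1}+\frac{3\eps}{U}(2k+1)^d\,.
\]
The sequence $b_k$ is bounded, so iterating gives $b_0\le C\eps/U$.
\end{proof}

\subsection{The sequential decomposition}

Let $\Ent$ denote entropy under $\mu$ relative to $d\omega$, that is, the expectation of minus the logarithm of the density. All entropies below are finite, since $\mu$ has a bounded density and $d\omega$ is finite. For $W\subset V$, $x\in V$, and $S\subset V\setminus\{x\}$, define
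\[
\mathcal F(W)=\Ent(\omega_W)-\E_\mu H_W\,,\qquad
\pi(x\,|\,S)=\Ent(\omega_x\,|\,\omega_S)-\E_\mu H_{x|S}\,.
\]
Write $W_{<x}$ for the set of cells of $W$ that precede $x$ lexicographically, and set $\pi_x=\pi(x\,|\,V_{<x})$. The chain rule gives $\mathcal F(W)=\sum_{x\in W}\pi(x\,|\,W_{<x})$. Since the boundary penalty is nonnegative,
\begin{equation}\label{eqSeq}
\log\Xi^+(V)\le\mathcal F(V)=\sum_{x\in V}\pi_x\,.
\end{equation}

\begin{lemma}\label{lemSeq}
We have $\pi_x\le\eps$ for all $x\in V$, and for every $W\subset V$,
\[
\mathcal F(W)\ge\sum_{x\in W}\pi_x-C\eps|\partial W|\,.
\]
\end{lemma}
\begin{proof}
The Gibbs variational inequality and~\eqref{C1} give $\pi(x\,|\,S)\le\eps$ for every $S$. Conditioning reduces entropy, so
\begin{equation}\label{eqMono}
\pi(x\,|\,S)\ge\pi(x\,|\,S')\quad\text{if $S\subset S'$ contain the same neighbors of $x$.}
\end{equation}
In particular $\pi(x\,|\,W_{<x})\ge\pi_x$ for $x\in W\setminus\partial W$. To handle $x\in\partial W$, it is enough to show that $\pi(x\,|\,S)\ge-C\eps$ for every $S$.

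Let $\Gamma$ consist of $x$ and its neighbors in $V$. By the Gibbs property of $\mu$, followed by~\eqref{C2} and Lemma~\ref{lemPure},
\[
\Ent(\omega_\Gamma\,|\,\omega_{V\setminus\Gamma})-\E_\mu H_{\Gamma|V\setminus\Gamma}
\ge\E_\mu\log\int\one\{\sigma\equiv+\text{ on }\Gamma\}\,e^{-H_{\Gamma|V\setminus\Gamma}}\,d\omega_\Gamma\ge-C\eps\,.
\]
Expand the left side by the chain rule, taking first the cells of $S\cap\Gamma$, then $x$, and then the rest of $\Gamma$. There are at most $3^d$ terms, each at most $\eps$, so each is at least $-C\eps$. The term for $x$ is $\pi(x\,|\,S\cup(V\setminus\Gamma))$, which is at most $\pi(x\,|\,S)$ by~\eqref{eqMono}.
\end{proof}

\subsection{Covering space with pieces of $V$}

\begin{proof}[Proof of Proposition~\ref{propSurf}]
Give the translates $V+z$ independent uniform labels in $[0,1]$. For a cell $y$, let $V+z(y)$ be the translate with the smallest label among those containing $y$. Then $y-z(y)$ is uniform in $V$. For $y\sim y'$, the probability that $z(y)\ne z(y')$ is at most
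\[
\frac{|(y-V)\,\triangle\,(y'-V)|}{|V|}\le\frac{2|\partial V|}{|V|}\,.
\]

Let $\Gamma$ consist of $\partial Q_n$ and the cells $y\in Q_n$ that have a neighbor $y'$ with $z(y')\ne z(y)$. Put $S=Q_n\setminus\Gamma$ and $W_z=\{y\in S:z(y)=z\}$. No edge joins two different sets $W_z$, and every cell of $\partial W_z$ is adjacent to $\Gamma$.

Fix the labels. Define a law for $\omega_S$ by placing on each $W_z$ the restriction of an independent sample of $\mu$, translated by $z$. Apply the Gibbs variational inequality with this law, and integrate over $\omega_\Gamma$ using~\eqref{C2} and Lemma~\ref{lemPure}. Together with Lemma~\ref{lemSeq}, this gives
\[
\log\Xi(Q_n)\ge\sum_z\mathcal F(W_z-z)-C\eps|\Gamma|\ge\sum_{y\in Q_n}\pi_{y-z(y)}-C\eps|\Gamma|\,.
\]
Now average over the labels, divide by $n^d$, and let $n\to\infty$. By~\eqref{eqSeq},
\[
\fp\ge\frac{\log\Xi^+(V)}{|V|}-C\eps\,\frac{|\partial V|}{|V|}\,.
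\]
If $C_2>C$, this contradicts the choice of $V$.
\end{proof}

\section{A forbidden gap}\label{secGap}

Let $\mu_n$ be the probability measure with partition function $\Xi(Q_n)$.

\begin{lemma}\label{lemGap}
If~\eqref{eqRange} holds with $c_0$ small enough, then for all $n$,
\[
\E_{\mu_n}\min_{\tau}\sum_{x\in Q_n}m_x^\tau\le C\,\frac{\eps}{U}\,n^d\,.
\]
\end{lemma}
\begin{proof}
Let $F$ be a set of edges in $Q_n$, and let $\Gamma$ be the set of its endpoints. By~\eqref{C1}, Proposition~\ref{propSurf}, and Lemma~\ref{lemP},
\begin{equation}\label{eqPeierls}
\mu_n(\text{all of $F$ disagrees})\le e^{\eps|\Gamma|-U|F|}\,\frac{\Xi(Q_n\setminus\Gamma)}{\Xi(Q_n)}\le e^{C\eps n^{d-1}-U|F|/2}\,.
\end{equation}

The disagreeing edges form a cut in $Q_n$, whose components we call \emph{contours}. By Lemma~\ref{lemCut}, each contour $\gamma$ is the cut of a set $W_\gamma$ with $|W_\gamma|\le n^d/2$. The sign is constant outside $\bigcup_\gamma W_\gamma$. The edge-isoperimetric inequality in the grid~\cite{BL} gives $|W_\gamma|^{(d-1)/d}\le C|\gamma|$. Hence $|W_\gamma|\le C|\gamma|^2$, and for small $c$ the number $u_\gamma:=cU|W_\gamma|/n$ is at most $U|\gamma|/4$.

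Expand $\prod_\gamma(1+(e^{u_\gamma}-1))$, where the product is over the contours present, and apply~\eqref{eqPeierls} to each subfamily. We find
\[
\log\E_{\mu_n}e^{\sum_\gamma u_\gamma}\le C\eps n^{d-1}+\sum_{\gamma'}u_{\gamma'}\,e^{-U|\gamma'|/4}\le C\eps n^{d-1}\,.
\]
The middle sum is over all connected cuts $\gamma'$, of which at most $C^kn^d$ have $k$ edges. By Jensen's inequality, $\E_{\mu_n}\sum_\gamma|W_\gamma|\le C(\eps/U)n^d$.

Finally, \eqref{C1} and~\eqref{C2} give $\E_{\mu_n}e^{U\sum_xm_x}\le e^{2\eps n^d}$, so $\E_{\mu_n}\sum_xm_x\le2(\eps/U)n^d$. Adding the two bounds proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmCrit}]
Let $|t|\le\eta U$. Since $|\nu|\le2A$, the system tilted by $e^{t\nu}$ is two-phase with parameters $(A,U,3A\eta U)$. These satisfy~\eqref{eqRange} for small $\eta_0$, because $\eta U\ge\sqrt U$. The function $f$ is convex. If it is differentiable at $t$, then by Chernoff's bound the average of $\nu$ over $Q_n$ tends to $f'(t)$ in probability in the tilted system. So Lemma~\ref{lemGap} and~\eqref{eqNu} give
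\begin{equation}\label{eqGap}
\operatorname{dist}\big(f'(t),\{0,1\}\big)\le C\eta\qquad\text{whenever $|t|<\eta U$ and $f'(t)$ exists.}
\end{equation}

We next claim that $|f(t)-t_+|\le C\eta^2U$, where $t_+=\max\{t,0\}$. The upper bound on $f$ follows from~\eqref{C1}, since $t\nu(\omega_x)\le t_++A|t|(m_x+\eta^2)$ and $A|t|\le U$. For the lower bound, restrict the untilted system to $\sigma\equiv\tau$ on $Q_n$. This event has weight at least $e^{-A\eta^2Un^d}$ by~\eqref{C2}. By~\eqref{C1}, the conditional mean of $\sum_xm^\tau_x$ on it is at most $2A\eta^2n^d$. Jensen's inequality and~\eqref{eqNu}, applied with each sign $\tau$, now give the claim.

Thus the chord of $f$ over $[-\eta U,0]$ has slope at most $C\eta$, and the chord over $[0,\eta U]$ has slope at least $1-C\eta$. By~\eqref{eqGap}, the monotone function $f'$ must jump by at least $1-C\eta\ge1/2$.
\end{proof}

\section{Hard spheres with a square well}\label{secWell}

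From now on, constants depend only on $d$. Let $\ell$ be large, and set
\[
r=\ell-1\,,\qquad\Lambda_x=\ell x+[0,\ell)^d\,,\qquad N=\rho\ell^d\,.
\]
Let $L_x$ be $\rho$ times Lebesgue measure on $\Lambda_x$. Let $B_v$ be the closed ball of radius $r$ about $v$, and put $b=\rho|B_0|$. We identify finite sets with their counting measures.

\subsection{Dense packings}

\begin{lemma}\label{lemPack}
Let $X\subset\Lambda_x$ be a packing.
\begin{enumerate}
\item[(a)] $|X|\le N+C\ell^{d-1}$.
\item[(b)] If $E$ is a ball $B_v$, or such a ball with a cube removed, then
\[
-C\ell^{d-1/2}\le(L_x-X)(E)\le(N-|X|)_++C\ell^{d-1/2}\,.
\]
\item[(c)] For small $s>0$, there are at least $N(1-Cs-C/\ell)$ axis-parallel cubes of side $s$ in $\Lambda_x$ that are at distance at least $1+s$ from each other and at least $2$ from $\Lambda_x^c$.
\end{enumerate}
\end{lemma}
\begin{proof}
A packing in a cube of side $a$ can be repeated with period $a+1$, so it has at most $\rho(a+1)^d$ points. This gives (a).

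For (b), cut $\Lambda_x$ into equal cubes of side about $\sqrt\ell$. Those that meet the boundary of $E$ have total volume $O(\ell^{d-1/2})$. Bounding the number of points in each cube gives the first inequality. The same bound for the complement of $E$ gives the second.

By averaging over translates, a cube of side $a$ contains a packing of at least $\rho a^d$ points. Dilate such a packing by $1+3\sqrt d\,s$ so that it fits in a cube of side $\ell-6$, and center a cube of side $s$ at each point. This gives (c).
\end{proof}

Let $M(\alpha,\alpha')=\int\alpha'(B_v)\,\alpha(dv)$, a symmetric bilinear form on signed measures. Given packings $X_x\subset\Lambda_x$, define
\[
G_{xy}=M(X_x,L_y-X_y)\,,
\]
which vanishes unless $x=y$ or $x\sim y$. It counts nearby pairs made of a particle and a hole. Define also
\begin{equation}\label{eqImp}
\hat m_x^-=\min\{1,|X_x|/N\}\,,\quad\hat m^+_x=1-\hat m^-_x\,,\quad\sigma_x=+\iff|X_x|\ge N/2\,,
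\end{equation}
and $\hat m_x=\hat m_x^{\sigma_x}$.

\begin{lemma}\label{lemG}
For all $x,y$,
\begin{equation}\label{eqGtwo}
-C\ell^{2d-1/2}\le G_{xy}\le C\ell^{2d}\big(\min\{\hat m^-_x,\hat m^+_y\}+\ell^{-1/2}\big)\,.
\end{equation}
For all finite $\Gamma$,
\begin{equation}\label{eqGlow}
\sum_{x,y\in\Gamma}G_{xy}\ge c\,\ell^{2d}\Big(\sum_{x\in\Gamma}\hat m_x+I_\Gamma\Big)-C\ell^{2d-1/2}|\Gamma|\,.
\end{equation}
\end{lemma}
\begin{proof}
The bounds~\eqref{eqGtwo} follow from Lemma~\ref{lemPack}(a) and (b).

For~\eqref{eqGlow}, cut each $\Lambda_x$ into $\lceil4\sqrt d\,\rceil^d$ equal subcubes. Say that two subcubes \emph{touch} if their closures meet; their points are then all within distance $r$. For a subcube $q\subset\Lambda_x$, let $g_q=\min\{1,|X_x\cap q|/(\rho|q|)\}$. If $q\subset\Lambda_x$ touches $q'\subset\Lambda_y$, then Lemma~\ref{lemPack}(b), applied to $B_v\setminus q'$ for $v\in X_x\cap q$ and to $B_v$ for the other points of $X_x$, gives
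\[
G_{xy}\ge c\,\ell^{2d}g_q(1-g_{q'})-C\ell^{2d-1/2}\,.
\]

Let $x=y$ or $x\sim y$, and let $g^*$ be the largest value of $g_q(1-g_{q'})$ over touching subcubes of $\Lambda_x\cup\Lambda_y$, allowing $q=q'$. If all these subcubes have $g_q\ge1/2$, then $\hat m^+_x,\hat m_y^+\le2g^*$. If all have $g_q<1/2$, then $\hat m^-_x,\hat m_y^-\le2g^*$. Otherwise $g^*\ge1/4$. In every case,
\[
G_{xx}+G_{xy}+G_{yx}+G_{yy}\ge c\,\ell^{2d}\min_\tau(\hat m_x^\tau+\hat m_y^\tau)-C\ell^{2d-1/2}\,.
\]
The minimum equals $2\hat m_x$ if $x=y$, and is at least $1/2$ if $\sigma_x\ne\sigma_y$. Sum over the cells and edges of $\Gamma$, and use the lower bound in~\eqref{eqGtwo}.
\end{proof}

\subsection{The cell system}

\begin{proof}[Proof of Theorem~\ref{thmWell}]
Let $X$ be a finite packing and $X_x=X\cap\Lambda_x$. Its energy is
\[
-\frac\beta2\big(M(X,X)-|X|\big)=\frac\beta2\sum_{x,y\in\Z^d}G_{xy}-\frac\beta2(b-1)|X|\,.
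\]
So at the activity $\lam_*=e^{-\beta(b-1)/2}$ it has weight $\exp(-\frac\beta2\sum_{x,y}G_{xy})$.

Let $\Omega$ be the set of packings in one cell. Let $d\omega$ be $e^{-\beta G_{xx}/2}$ times the measure $\sum_k\frac1{k!}dv_1\cdots dv_k$. Set $\Phi_{xy}=\frac\beta2(G_{xy}+G_{yx})$ if $X_x\cup X_y$ is a packing, and $\Phi_{xy}=\infty$ otherwise. Take the signs and impurities from~\eqref{eqImp}, and let $\nu=|X_x|/N$. The weights of the two models in a cube differ only by boundary terms, so $f(t)=\ell^dp(\lam_*e^{t/N})$.

Let $U=c\beta\ell^{2d}$ with $c$ small. The measure $\sum_k\frac1{k!}dv_1\cdots dv_k$ has mass $e^{\ell^d}$ on a cell. Hence Lemma~\ref{lemG} gives~\eqref{C1} with $\eps=C\beta\ell^{2d-1/2}+\ell^d$.

For~\eqref{C2} with $\tau=-$, leave $\Gamma$ empty of particles. For $\tau=+$, put one particle in each cube of Lemma~\ref{lemPack}(c), in every cell of $\Gamma$. No hard core is violated, whatever $\omega_S$ is. By~\eqref{eqGtwo}, condition~\eqref{C2} holds with $A=C$ and
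\[
\eps=C\beta\ell^{2d}(s+\ell^{-1/2})+C\ell^d\log(1/s)\,.
\]

Take $A=A(d)$ large, fix a small $\eta\le\eta_0$, and let $s=\eta^2$. Once $\ell$ and $\beta\ell^d$ are large enough, we have $\eps\le A\eta^2U$ and $U\ge\eta^{-2}$, and~\eqref{eqNu} holds by Lemma~\ref{lemPack}(a). Since $\lam p'(\lam)=\rho f'(t)$, Theorem~\ref{thmCrit} gives~\eqref{eqJump}.
\end{proof}

\section{A repulsive potential}\label{secRep}

We keep the notation of Section~\ref{secWell}, with $\ell$ a large integer. Set
\[
s=1/\ell\,,\qquad w=\exp(-\ell^{d+1/4})\,,\qquad\delta=w^2\,,\qquad h=\log(1/\delta)=2\ell^{d+1/4}\,.
\]
For a sequence of bits $\xi_0,\xi_1,\dots$ to be chosen below, define
\begin{equation}\label{eqPhi}
\phi(v)=\begin{cases}
+\infty&\text{if }\|v\|<\delta/2\text{ or }\delta<\|v\|<1\,,\\
h&\text{if }\delta/2\le\|v\|\le\delta\,,\\
\xi_{\lfloor\|v\|/w\rfloor}\log4&\text{if }1\le\|v\|\le r\,,\\
0&\text{if }\|v\|>r\,.
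\end{cases}
\end{equation}

A configuration of finite energy splits into \emph{clusters} of diameter at most $\delta$, which are at distance at least $1$ from each other. A cluster has at most $n_0=5^d$ points. Its \emph{root} is its lexicographically first point, and the roots form a packing. Clusters of one and two points are \emph{singles} and \emph{pairs}.

After integrating over its shape, a cluster of $n$ points with a given root has activity
\[
\zeta_n=c_n\,\lam^n\,\delta^{d(n-1)}e^{-h\binom n2}\,,
\]
where $c_n\ge0$ depends only on $d$ and $n$, with $c_1=1$ and $c_2>0$.

\subsection{Averaging over the shells}

Let $g(v)=4^{-\xi_{\lfloor\|v\|/w\rfloor}}$ and $\bar g_j=(1+4^{-j})/2$. The next lemma averages the activity function that fixed clusters create for a new cluster.

\begin{lemma}\label{lemShell}
For large $\ell$ there is a sequence $\xi$ with the following property. Let $q$ be an axis-parallel cube of side $s$. Let $Y_1,\dots,Y_k$ be clusters whose roots are at least $1/2$ apart and at distance between $2$ and $r-2$ from the center of $q$. Then for every cluster $Y$ rooted at the origin,
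\[
\frac1{|q|}\int_q\prod_{j=1}^k\ \prod_{u\in Y,\,u'\in Y_j}g(v+u-u')\,dv
\]
is within a factor of $2$ of $\prod_j\bar g_{|Y||Y_j|}$.
\end{lemma}
\begin{proof}
We may center $q$ at the origin. Note that $k\le C\ell^d$, and that a slab or spherical shell of thickness $a$ covers at most a fraction $Ca/s$ of $q$. Choose the bits independently and uniformly.

Fix exponents $e_1,\dots,e_k\le n_0^2$ and points $y_1,\dots,y_k$ of the grid $(\delta/\sqrt d)\Z^d$ that are at least $1/4$ apart and have $1\le\|y_j\|\le r-1$. Let $\Psi(\xi)$ be the average of $\prod_jg(v-y_j)^{e_j}$ over $v\in q$.

If $v-y_i$ and $v-y_j$ use the same bit for some $i\ne j$, then $\big|\|v-y_i\|^2-\|v-y_j\|^2\big|\le2\ell w$. This confines $v$ to a slab of thickness $C\ell w$. For all other $v$ the product has mean $\prod_j\bar g_{e_j}$. Therefore
\[
\Big|\E\Psi-\prod_j\bar g_{e_j}\Big|\le Ck^2\ell w/s\le w^{1/4}\,.
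\]
Changing $\xi_i$ changes $\Psi$ by at most the fraction $\theta_i$ of $q$ on which this bit is used. We have $\theta_i\le Ckw/s$ and $\sum_i\theta_i\le k$. McDiarmid's inequality~\cite{McD} bounds the probability that $|\Psi-\E\Psi|>w^{1/4}$ by
\[
2\exp\Big(-2w^{1/2}\Big/\sum_i\theta_i^2\Big)\le2\exp\big(-cw^{-1/2}\ell^{-2d-1}\big)\,.
\]
There are at most $\exp(C\ell^dh)$ choices of points and exponents. So for large $\ell$, some $\xi$ has $|\Psi-\prod_j\bar g_{e_j}|\le2w^{1/4}$ for all of them.

Given the clusters, let $y_j$ be a grid point nearest to the root of $Y_j$, and let $e_j=|Y||Y_j|$. The two integrands agree unless some $\|v-y_j\|$ is within $3\delta$ of $w\Z$. This happens on a fraction at most $Ck\delta/w\le w^{1/4}$ of $q$. The total error is thus at most $3w^{1/4}$, while $\prod_j\bar g_{e_j}\ge2^{-k}\ge6w^{1/4}$.
\end{proof}

Fix this $\xi$, and set $J_{nn'}=-\log\bar g_{nn'}$. We assign each cluster to the cell that contains its root. Clusters in distinct non-adjacent cells do not interact.

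\begin{lemma}\label{lemPattern}
Take a configuration $\omega$ of finite energy on the cells $\Gamma\cup S$, and enclose each root in $\Gamma$ in an axis-parallel cube of side $s$. Let these roots move independently and uniformly in their cubes, carrying arbitrary fixed clusters of the original sizes. Consider the pairs of distinct clusters of which at least one belongs to $\Gamma$. Let $E$ be their total energy, with $\phi$ replaced by $0$ at distances below $1$. Let $\bar E$ be the sum of $J_{nn'}$ over those pairs whose roots in $\omega$ are within distance $r$, where $n,n'$ are the two sizes. Then the mean of $e^{-E}$ is $\exp(-\bar E+O(\ell^{2d-1}|\Gamma|))$.
\end{lemma}
\begin{proof}
Call two clusters \emph{regular} if their roots in $\omega$ are at distance between $3$ and $r-3$. Each cluster has $O(\ell^{d-1})$ other partners within distance $r+1$, and each of these contributes $O(1)$ to $E$ and to $\bar E$. We may therefore keep only the regular pairs.

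Integrate out the roots one at a time. By Lemma~\ref{lemShell}, each step replaces the remaining factors that involve this root by the constants $e^{-J_{nn'}}$, up to a factor of $2$. There are $O(\ell^d|\Gamma|)$ steps.
\end{proof}

Put $a_n=J_{nn}/2$. For $n,n'\in\{1,2\}$ we have
\begin{equation}\label{eqKappa}
J_{nn'}=a_n+a_{n'}+\kappa\,\one\{n\ne n'\}\,,\qquad\kappa=\frac12\log\frac{\bar g_1\bar g_4}{\bar g_2^2}=\frac12\log\frac{1285}{1156}>0\,.
\end{equation}
So the averaged interaction favors like neighbors.

\subsection{The cell system}

We work at the activity $\lam_*=e^P$, where
\[
P=(d+1)h-\log c_2+b(a_2-a_1)\,.
\]
Since $b=O(\ell^d)$, we have $P=O(\ell^{d+1/4})$ and
\begin{equation}\label{eqZeta}
\log\zeta_1=P\,,\qquad\log\zeta_2=P+b(a_2-a_1)\,,\qquad\log\zeta_n\le P-h/2\quad(n\ge3)\,.
\end{equation}
The last bound holds because $\log\zeta_n\le P-\binom{n-1}2h+O(\ell^d)$.

In the cell $x$, let $X_x$ be the set of roots of pairs, and let $X_x'$ be the set of roots of singles and pairs. Define $G_{xy}$, $\sigma_x$, and $\hat m^\pm_x$ from the packings $X_x$ as in Section~\ref{secWell}, and set
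\[
D_x=(N-|X'_x|)_+\,,\qquad m^\pm_x=\min\{1,\hat m_x^\pm+D_x/N\}\,.
\]
By Lemma~\ref{lemPack}(a), the cell has at most $N-|X'_x|+C\ell^{d-1}$ clusters of size three or more.

Let $E_{xy}$ be the interaction energy between the clusters of $x$ and those of $y$. Let $E_{xx}$ be the energy between distinct clusters of $x$. Let $\bar E_{xy}$ and $\bar E_{xx}$ be the corresponding sums of $J_{nn'}$ over roots within distance $r$. Finally, put
\[
\psi_{xy}=M\big(a_1L_x+(a_2-a_1)X_x,\,L_y\big)\,,
\]
which depends only on the configuration in $x$. We have
\begin{equation}\label{eqPsi}
\psi_{xx}+\sum_{y\sim x}\psi_{xy}=b\big(a_1N+(a_2-a_1)|X_x|\big)\,.
\end{equation}

In $\bar E_{xy}$, discard the clusters of size three or more and expand the rest using~\eqref{eqKappa}. Then replace $X'_x,X'_y$ by $L_x,L_y$ using Lemma~\ref{lemPack}(b). This gives
\begin{equation}\label{eqEbar}
\begin{aligned}
\bar E_{xy}&=\psi_{xy}+\psi_{yx}+\kappa(G_{xy}+G_{yx})+O\big(\ell^d(D_x+D_y)+\ell^{2d-1/2}\big)\,,\\
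\bar E_{xx}&=\psi_{xx}+\kappa G_{xx}+O\big(\ell^dD_x+\ell^{2d-1/2}\big)\,.
\end{aligned}
\end{equation}
Let $C_3$ exceed the implied constants, and set $\chi_{xy}=\psi_{xy}-C_3\ell^dD_x$.

We can now define the cell system. Let $\Omega$ be the set of finite-energy cluster configurations in one cell. Let $d\omega$ be the measure in which clusters of size $n$ have activity $\zeta_n$, multiplied by
\[
\exp\Big(-E_{xx}-\sum_{y\sim x}\chi_{xy}-N(P-ba_1)\Big)\,.
\]
Set $\Phi_{xy}=E_{xy}-\chi_{xy}-\chi_{yx}$. In a cube, the terms $\chi_{xy}$ cancel except at the boundary.

\begin{lemma}\label{lemRepTwo}
For large $\ell$, this system is two-phase with $A=C$, $U=c\,\ell^{2d}$, and $\eps=C\ell^{2d-1/2}$.
\end{lemma}
\begin{proof}
We first estimate the averaged weights. Let $\bar\Phi_{xy}=\bar E_{xy}-\chi_{xy}-\chi_{yx}$. By~\eqref{eqEbar} and the choice of $C_3$,
\begin{equation}\label{eqPhibar}
-C\ell^{2d-1/2}\le\bar\Phi_{xy}-\kappa(G_{xy}+G_{yx})\le C\ell^d(D_x+D_y)+C\ell^{2d-1/2}\,.
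\end{equation}
The averaged logarithmic weight of a single cell is
\[
\Theta_x=\sum_{Y}\log\zeta_{|Y|}-\bar E_{xx}-\sum_{y\sim x}\chi_{xy}-N(P-ba_1)\,,
\]
where $Y$ runs over its clusters. By~\eqref{eqZeta}, \eqref{eqPsi}, and~\eqref{eqEbar},
\begin{equation}\label{eqTheta}
\Theta_x=(|X_x'|-N)P+\sum_{|Y|\ge3}\log\zeta_{|Y|}-\kappa G_{xx}+O\big(\ell^dD_x+\ell^{2d-1/2}\big)\,.
\end{equation}
The first two terms add up to at most $-hD_x/2+CP\ell^{d-1}$. Since $h/\ell^d\to\infty$ and $P\ell^{d-1}\le\ell^{2d-1/2}$, we get
\begin{equation}\label{eqThetaUp}
\Theta_x\le-\kappa G_{xx}-\frac h4D_x+C\ell^{2d-1/2}\,.
\end{equation}

To prove~\eqref{C1}, cut the cells of $\Gamma$ into cubes of side $s$. Each cube contains at most one root. A \emph{pattern} records which cubes contain a root, and the sizes of those clusters. There are at most $\exp(C\ell^d|\Gamma|\log\ell)$ patterns. A pattern determines $\sigma_x$, $m_x$, and $D_x$, and it determines each $\chi_{xy}$ with $x\in\Gamma$ up to $O(\ell^{2d-1})$.

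For each pattern that contributes, pick one configuration with this pattern that is compatible with $\omega_S$. Drop the hard cores between clusters and apply Lemma~\ref{lemPattern}. The integral of $e^{-H_{\Gamma|S}}$ over the pattern is at most
\[
\exp\Big(\sum_{x\in\Gamma}\Theta_x-\sum\bar\Phi_{xy}+C\ell^{2d-1}|\Gamma|\Big)\,,
\]
evaluated at the chosen configuration. The second sum is over the edges in $H_{\Gamma|S}$. By~\eqref{eqPhibar}, \eqref{eqThetaUp}, and Lemma~\ref{lemG}, the exponent is at most
\[
-c\,\ell^{2d}\Big(\sum_{x\in\Gamma}m_x+I_\Gamma\Big)+C\ell^{2d-1/2}|\Gamma|\,.
\]
Summing over patterns proves~\eqref{C1}.

To prove~\eqref{C2}, take the cubes of Lemma~\ref{lemPack}(c) in every cell of $\Gamma$. Root a pair in each cube if $\tau=+$, and a single if $\tau=-$. Since $2\delta\le s$, no hard core is violated. Each $x\in\Gamma$ has $\sigma_x=\tau$, $m_x^\tau\le C/\ell$, and $D_x\le C\ell^{d-1}$. So~\eqref{eqTheta}, \eqref{eqPhibar}, and~\eqref{eqGtwo} give
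\[
\Theta_x\ge-C\ell^{2d-1/2}\,,\qquad\bar\Phi_{xy}\le C\ell^{2d}\big(m_y^\tau+\ell^{-1/2}\big)\qquad(x\in\Gamma,\ y\sim x)\,.
\]
The volumes of the cubes contribute a factor at least $\exp(-C\ell^d|\Gamma|\log\ell)$. The lower bound in Lemma~\ref{lemPattern} now gives~\eqref{C2}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmRep}]
Let $\eta=\ell^{-1/4}$, and define $\nu$ so that the clusters of a cell contain $N(1+\nu)$ particles in total. This number is $N+|X_x|+O(D_x+\ell^{d-1})$, so~\eqref{eqNu} holds for a suitable $A=A(d)$. By Lemma~\ref{lemRepTwo}, Theorem~\ref{thmCrit} applies once $\ell$ is large.

Assigning clusters to the cells of their roots changes the region occupied by the particles by at most $\delta$, which does not affect the pressure. Hence
\[
\ell^dp(\lam_*e^{t/N})=f(t)+t+N(P-ba_1)\,.
\]
So $\lam p'(\lam)=\rho(1+f'(t))$, and the jump of $f'$ gives~\eqref{eqJump}.
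\end{proof}

\end{document}
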